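\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ov}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Off}{\mathrm{Off}}
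\newcommand{\zxz}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}
\title{The Weyl bound for triple product $L$-functions of prime levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Weyl bound for the central value of the triple product $L$-function of three holomorphic newforms of balanced weights, when their levels are, apart from a fixed common factor, pairwise coprime and roughly in geometric progression. This includes three distinct primes of the same size. Applied to three conjugates of one Hilbert newform, it gives the Weyl bound in a family indexed by a single prime level. By a related argument we remove the positivity hypothesis from Hu's hybrid Weyl bound for Rankin--Selberg $L$-functions, up to a small loss which disappears under the Ramanujan conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
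For an $L$-function of conductor $C$, the convexity bound at the central point is $C^{1/4+\epsilon}$, the Burgess bound is $C^{3/16+\epsilon}$, and the Weyl bound is $C^{1/6+\epsilon}$. In the level aspect, the Weyl bound has mostly been reached through the small families which exist when a local component is sufficiently ramified. A newform of prime level belongs to no such family. The purpose of this paper is to show that the Weyl bound can nevertheless be proved for triple products of such forms, by playing the three levels against each other.

\subsection{The Weyl exponent in the level aspect}
Hu \cite{Hu20} derived Petersson/Kuznetsov formulae for families with prescribed local ramification, and used them to prove
\begin{equation}\label{Eq:Hu}
L(1/2,f\times g)\ll_{p,\epsilon}(MN)^\epsilon\left(M^{1/2}+(MN)^{1/3}+N^{1/2}\right)
\end{equation}
for holomorphic newforms $f$ of level $N=p^c$ and $g$ of square-free level $M$ prime to $p$. This is the Weyl bound for $M^{1/2}\le N\le M^2$. It assumes that the central values in the family are non-negative, which is known for dihedral $g$. The earlier works \cite{FW,HT,HN} also rely on positivity.

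For standard $L$-functions, the cubic moment gives the Weyl bound for square conductors \cite{CI,PY,HPY}, and Yang \cite{Ya} treats simple supercuspidal ramification. For triple products with two forms fixed, the Weyl bound is due to Blomer, Jana and Nelson \cite{BJN} in the Archimedean aspect, and to Miao and Zhang \cite{MZ} for cubic level under the Ramanujan conjecture.

When all three levels vary, subconvexity was proved by Hu, Michel and Nelson \cite{HMN} and made explicit by Miao \cite{Mi}. For Maass forms whose levels are pairwise coprime with product $P$, the convexity bound is $P^{1+\epsilon}$, and the general bound in \cite{Mi} is $P^{1-1/42+\epsilon}$ if one assumes the Ramanujan conjecture. For Rankin--Selberg $L$-functions with two varying levels and no positivity, see \cite{HM,Ye,HMN,HY}.

\subsection{Main results}
\subsubsection{Triple product $L$-functions}\label{Sec:setting}
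Fix a totally real field $F$ and a square-free ideal $\fd$. For $i=1,2,3$, let $\pi_i$ be the cuspidal representation of $\PGL_2(\A_F)$ generated by a holomorphic newform of fixed even weights and of level $\fd\fn_i$. We assume that $\fd,\fn_1,\fn_2,\fn_3$ are pairwise coprime, and denote
$$N_i=\Nm(\fn_i),\qquad P=N_1N_2N_3.$$
The conductor of $L(s,\pi_1\times\pi_2\times\pi_3)$ is then $\asymp P^4$. We work in one of two cases.
\begin{enumerate}
\item[(a)] The weights are \emph{balanced}: at every real place, each weight is less than the sum of the other two. We put $\vartheta=0$.
\item[(b)] $F=\Q$ and the weights are not balanced. We let $\vartheta$ be an admissible exponent towards the Ramanujan conjecture, for example $\vartheta=7/64$ \cite{KS}.
\end{enumerate}
Implied constants may depend on $F$, $\fd$, the weights and $\epsilon$.

\begin{theo}\label{Theo:main}
Suppose that $N_2\le N_3$. Then
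$$L(1/2,\pi_1\times\pi_2\times\pi_3)\ll P^\epsilon\left(N_1N_2+(N_1N_2)^{1/2+\vartheta}N_3\right).$$
In particular, if the weights are balanced and $N_1N_2\asymp N_3^2$, we have the Weyl bound
$$L(1/2,\pi_1\times\pi_2\times\pi_3)\ll P^{2/3+\epsilon}.$$
\end{theo}

No factorization of the levels is required. For example, let $f_1,f_2,f_3$ be classical newforms of weight $2$ and levels $dq_1,dq_2,dq_3$, where $d$ is a fixed prime and the $q_i\neq d$ are distinct primes in $[q,2q]$. Then the central value is $O(q^{2+\epsilon})$, while convexity gives $O(q^{3+\epsilon})$. The root number is $+1$ when $a_d(f_1)a_d(f_2)a_d(f_3)=1$.

Conjugate primes have equal norms, so we also get a result in which only one form varies.

\begin{cor}\label{Cor:pure}
Let $F/\Q$ be Galois, let $1,\sigma,\tau$ be distinct automorphisms of $F$, and let $\fd$ be Galois stable. Let $\fp\nmid\fd$ lie over a totally split prime $p$, and let $\pi$ have fixed parallel even weight and level $\fd\fp$. Then
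$$L(1/2,\pi\times\pi^\sigma\times\pi^\tau)\ll p^{2+\epsilon}\ll C(\pi\times\pi^\sigma\times\pi^\tau)^{1/6+\epsilon}.$$
\end{cor}
If $[F:\Q]$ is even and $\fd=(1)$, all the $L$-functions in this family have root number $+1$.

\subsubsection{A flexible version}
Theorem \ref{Theo:main} is the case $\fr_2=(1)$, $\fr_3=\fn_3$ of the following result.

\begin{theo}\label{Theo:flex}
For $i=2,3$ choose any factorization $\fn_i=\fa_i\fr_i$ into coprime ideals, of norms $A_i$ and $R_i$. Then
$$L(1/2,\pi_1\times\pi_2\times\pi_3)\ll P^{1+\epsilon}\left(\frac1{R_2R_3}+N_1^{-1/2+\vartheta}\left(A_2^{-1/2}+R_3^{-1/2+\vartheta}\right)\left(A_3^{-1/2}+R_2^{-1/2+\vartheta}\right)\right).$$
\end{theo}

\begin{cor}\label{Cor:ranges}
Suppose that the weights are balanced, and that $N_2\le N_3\le N_1$.
\begin{enumerate}
\item If $N_1\le P^{3/4}$, the Burgess bound $L(1/2,\pi_1\times\pi_2\times\pi_3)\ll P^{3/4+\epsilon}$ holds.
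\item If $N_1\le P^{2/3}$, $N_3\le P^{1/3}$, and every prime power dividing $\fn_2\fn_3$ has norm at most $P^\eta$, then $L(1/2,\pi_1\times\pi_2\times\pi_3)\ll P^{2/3+\eta/2+\epsilon}$.
\end{enumerate}
\end{cor}

\subsubsection{Rankin--Selberg $L$-functions}
We now return to the setting of \eqref{Eq:Hu}, with $\vartheta$ as in case (b).

\begin{theo}\label{Theo:RS}
Let $p$ be an odd prime. Let $f$ and $g$ be holomorphic newforms of fixed weights and trivial nebentypus, of levels $N=p^c$ and $M$, where $M$ is any positive integer prime to $p$. Then
$$L(1/2,f\times g)\ll_{p,\epsilon}(MN)^\epsilon\left(M^{1/2}+M^{\vartheta/3}(MN)^{1/3}+M^{1/4+\vartheta/2}N^{3/8}\right).$$
\end{theo}

\begin{rem}
There is no positivity hypothesis here, and $M$ need not be square-free. For $\vartheta=0$ the bound implies \eqref{Eq:Hu}, and is stronger when $N>M^2$. Unconditionally it is $M^{7/192}(MN)^{1/3+\epsilon}$ for $M^{25/64}\le N\le M^{25/16}$, and at most $M^{7/128}(MN)^{1/3+\epsilon}$ throughout $M^{1/2}\le N\le M^2$.
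\end{rem}

\begin{rem}
The method has two limitations. For prime levels it reaches the Weyl exponent only near a geometric progression, and it saves nothing when two of the three forms are fixed. Also, outside case (a) Maass forms enter the argument, and we have not been able to remove $\vartheta$.
\end{rem}

\subsection{Basic strategies}
\subsubsection{Using the spectral gap twice}
Suppose that the $N_i$ are primes of size $q$ and that $\vartheta=0$. For suitable unit vectors $\varphi_i\in\pi_i$, the central value is about $q^3|I|^2$, where $I=\int\varphi_1\varphi_2\varphi_3$. So we need $|I|^2\ll q^{-1+\epsilon}$. Following Venkatesh \cite{Ve} and Michel--Venkatesh \cite{MV}, we remove $\varphi_1$ by the Cauchy--Schwarz inequality and regroup the four remaining factors. We also use the invariance of $\varphi_1$ under a maximal compact subgroup at $N_3$. With $k$ running over this subgroup,
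$$|I|^2\le\E_k\int(\varphi_2\,\ov{k\varphi_2})(\varphi_3\,\ov{k\varphi_3}).$$
The constant functions contribute $O(1/q)$. For the rest, the Hecke operator at $N_1$ saves $q^{1/2}$.

The other $q^{1/2}$ has to come from $N_2$. The second bracket is invariant under a maximal compact subgroup there, so the first may be averaged over the elements $\kappa$ of this subgroup. We need square-root cancellation in that average. Spectrally this asks for a Lindel\"of-on-average bound for $L(1/2,\pi_2\times\pi_2\times\pi')$, of conductor $q^{12}$, over about $q^2$ representations $\pi'$, which looks as hard as the original problem. The key observation is that $k$ and $\kappa$ commute, so that
\begin{equation}\label{Eq:box}
\E_k\Big\|\E_\kappa\kappa(\varphi\,\ov{k\varphi})\Big\|^2=\E_{k,\kappa}\int\varphi\cdot\ov{k\varphi}\cdot\ov{\kappa\varphi}\cdot k\kappa\varphi=\E_\kappa\Big\|\E_kk(\varphi\,\ov{\kappa\varphi})\Big\|^2.
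\end{equation}
This is the familiar symmetry of the Gowers box norm. For $\varphi=\varphi_2$, the inner average on the right is a Hecke operator at $N_3$, and its spectral gap gives exactly the missing saving. No amplifier is used.

\subsubsection{Prime power level}
For Theorem \ref{Theo:RS} the third form is an Eisenstein series. We average over a compact group at $p$ of adjustable size, which plays the role of the adjustable families in \cite{Hu20}. Our test vector for $f$ is essentially the minimal vector of \cite{HNS,HN} or the microlocal lift of \cite{Ne}. We bound products of its translates, and of translates of the Eisenstein series, using only invariance and positivity of Hermitian forms. This idea comes from Bernstein and Reznikov \cite{BR}.

\subsection{The structure of the paper}
Section \ref{Sec2} collects notations and standard facts. Section \ref{Sec3} proves the results on triple products. Section \ref{Sec4} studies the test vectors at $p$, and Section \ref{Sec5} proves Theorem \ref{Theo:RS}.

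\section{Preliminaries}\label{Sec2}
\subsection{Notations}
Let $G$ be the projective unit group of a quaternion algebra over $F$ which is unramified outside $\fd\infty$. Either the algebra is totally definite and $\vartheta=0$, or $F=\Q$ and $\vartheta$ is as in case (b). We give $[G]=G(F)\backslash G(\A_F)$ volume $1$, and write $g\varphi$ for the right translate of $\varphi$ by $g$. The symbol $\E$ denotes an average for the invariant probability measure. We put
$$n(x)=\zxz1x01,\qquad \bar n(x)=\zxz10x1,\qquad a(y)=\zxz y001.$$

For an ideal $\fc=\prod\fp^{c_\fp}$ prime to $\fd$, define
$$K_\fc=\prod_{\fp|\fc}\PGL_2(O_\fp),\qquad t_\fc=\prod_{\fp|\fc}a(\varpi_\fp^{-c_\fp}),\qquad K'_\fc=t_\fc K_\fc t_\fc^{-1}.$$
Thus $K_\fc\cap K'_\fc=K_0(\fc)$. Let $e_\fc$ and $e'_\fc$ be the operators of averaging over $K_\fc$ and $K'_\fc$. They are orthogonal projections.

Representations generated by holomorphic newforms of even weights are tempered, by Deligne's theorem and \cite{Bl}. Hence their Euler factors at the points we use are $\asymp1$, and omitting those at the ramified primes costs $P^{o(1)}$. We also use the standard bound $L(1,\pi,\Ad)\ll C(\pi)^\epsilon$, and for $F=\Q$ the bound $L(1,\pi,\Ad)\gg C(\pi)^{-\epsilon}$ of \cite{HL}.

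\subsection{Newforms and local period integrals}
In this subsection we work over a non-Archimedean local field with residue field of order $q$. Let $\pi$ be a tempered irreducible representation of $\PGL_2$ of conductor $\fp^c$, $c\ge1$, with unit newform $v$. Write $K,K',t$ for $K_{\fp^c},K'_{\fp^c},t_{\fp^c}$, and take $\Vol(K)=1$.

\begin{lem}\label{Lem:Schur}
Let $J=K$ or $K'$, and let $d=q^c(1-q^{-2})$. For $w\in\pi$, and for a unit vector $v'$ in any unitary representation of $J$,
$$\E_{k\in J}|\la w,kv\ra|^2\le\frac{\|w\|^2}d,\qquad\Big\|\E_{k\in J}kv\otimes kv'\Big\|^2\le\frac1d.$$
\end{lem}
\begin{proof}
By \cite{Ca}, $v$ generates an irreducible representation of $K$, of dimension $q$ if $c=1$ and $d$ if $c\ge2$. The same holds for $K'$, as the Atkin--Lehner element exchanges $K$ and $K'$ and preserves the line of $v$. Both bounds now follow from Schur orthogonality.
\end{proof}

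The next lemma is known, see \cite{Hu17}. We include a short proof. Let $\mathbf N$ be the upper unipotent subgroup.

\begin{lem}\label{Lem:localperiod}
Let $\pi'$ and $\pi''=\pi(\chi,\chi^{-1})$ be unramified and tempered. Let $v'\in\pi'$ and $v''\in\pi''$ be unit vectors fixed by $K$ and $K'$ respectively. Realize $v,v'$ as Whittaker functions $W,W'$ for opposite unramified additive characters, and $v''$ as a function $h$ in the induced model. Then, with absolute implied constants,
$$\int_{\PGL_2}\la gv,v\ra\la gv',v'\ra\la gv'',v''\ra\,dg\asymp\Big|\int_{\mathbf N\backslash\PGL_2}WW'h\Big|^2\asymp q^{-c}.$$
\end{lem}
\begin{proof}
The first two quantities agree up to local zeta values, by \cite[Lemma 3.4.2]{MV}. By the Iwasawa decomposition the second integral is $\ell\left(\int_Kh(k)\,kW\,dk\right)$, where
$$\ell(W)=\int W(a(y))W'(a(y))\chi(y)|y|^{-1/2}d^\times y.$$
We may take $h$ to be the translate by $t$ of the standard spherical vector. If the lower left entry of $k\in K$ generates, together with $\fp^c$, the ideal $\fp^i$, then $h(k)=h_i:=(\chi(\varpi)q^{-1/2})^{c-2i}$. So $h|_K$ is a linear combination of the characteristic functions of $K_0(\fp^i)$, $0\le i\le c$. Those with $i<c$ annihilate the newform. The integral therefore equals
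$$(h_c-h_{c-1})\Vol(K_0(\fp^c))\,\ell(W).$$
Here $|h_c-h_{c-1}|\asymp q^{c/2}$, the volume is $\asymp q^{-c}$, and $\ell(W)=W(1)W'(1)L(1/2,\pi\times\pi'\otimes\chi)$ has size $\asymp1$.
\end{proof}

\subsection{The spectral gap}
The one-dimensional subrepresentations of $L^2([G])$ are spanned by the Hecke characters $\chi$ with $\chi^2=1$, composed with the reduced norm. Let $\Psi^\flat$ be the projection of $\Psi$ onto their closed span. If $\varphi,\varphi'$ lie in an infinite-dimensional cuspidal representation $\pi$, then
\begin{equation}\label{Eq:flat}
(\varphi\ov{\varphi'})^\flat=\sum_{\chi:\ \pi\otimes\chi\simeq\pi}\la\chi\varphi,\varphi'\ra\chi,
\end{equation}
and the sum has at most four terms.

\begin{lem}\label{Lem:gap}
Let $\Psi\in L^2([G])$ be $K'_\fc$-invariant. Then $\|e_\fc(\Psi-\Psi^\flat)\|\ll\Nm(\fc)^{-1/2+\vartheta+\epsilon}\|\Psi\|$. Consequently, for $K_\fc$-invariant $\Psi_1\in L^2([G])$,
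$$\int_{[G]}\Psi_1\Psi=\int_{[G]}\Psi_1^\flat\Psi^\flat+O\left(\Nm(\fc)^{-1/2+\vartheta+\epsilon}\|\Psi_1\|\|\Psi\|\right).$$
\end{lem}
\begin{proof}
The function $t_\fc^{-1}\Psi$ is $K_\fc$-invariant, and $e_\fc t_\fc$ acts on each of its spectral components by the value of the spherical function at $t_\fc$. For infinite-dimensional components this value is $\ll\Nm(\fc)^{-1/2+\vartheta+\epsilon}$. In the totally definite case all such components correspond to holomorphic newforms, so $\vartheta=0$ is allowed.
\end{proof}

\subsection{The averaged mass}
We need no bound for the $L^4$-norm of a newform. The following weaker statement suffices.

\begin{lem}\label{Lem:mass}
Let $\pi$ be an automorphic representation of $G$ which corresponds to a holomorphic newform, and let $\varphi\in\pi$ be a factorizable unit vector. Suppose that its components at $\fd\infty$ come from a fixed finite set of smooth vectors, and are weight vectors at the real places. Suppose that outside $\fd$ it is fixed by the principal congruence subgroup of level $\fc$, and let $C=\Nm(\fc)$. Then
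$$\big\|e_\fc|\varphi|^2\big\|\ll C^\epsilon.$$
If $G=\PGL_2/\Q$, view the average $\rho$ of $|\varphi|^2$ over $\PGL_2(\widehat\Z)$ as a function on $\mathrm{SL}_2(\Z)\backslash\mathbb H$. Then for small $\epsilon>0$ and all $y>0$,
\begin{equation}\label{Eq:constantterm}
\int_0^1\rho(x+iy)\,dx\ll C^{2\epsilon}y^{-\epsilon}.
\end{equation}
\end{lem}
\begin{proof}
The vector $\varphi$ is reproduced by convolution with a fixed smooth compactly supported function at $\fd\infty$. By the Cauchy--Schwarz inequality there is thus a fixed compact set $\Omega\subset G(\A_F)$ such that
\begin{equation}\label{Eq:mult}
e_\fc|\varphi|^2(x)\ll\int_\Omega|\varphi(xg)|^2dg\ll\#\{\gamma\in G(F):x^{-1}\gamma x\in\Omega\Omega^{-1}\}.
\end{equation}
This is bounded if $[G]$ is compact, so let $G=\PGL_2/\Q$.

Let $S$ be the set of primes dividing $\fc\fd$. Write the Whittaker function of $\varphi$ as $c_\varphi\prod W_v$, where $W_\infty$ is fixed, $W_\ell$ has norm $1$ for $\ell\in S$, and $W_\ell(1)=1$ otherwise. The Rankin--Selberg formula for $\|\varphi\|$ gives $|c_\varphi|^2\ll C^\epsilon$. For $\ell\in S$, the function $w_\ell(t)=\E_{k\in\PGL_2(\Z_\ell)}|W_\ell(a(t)k)|^2$ depends only on $|t|$, and $\sum_jw_\ell(\ell^j)=1$. Parseval's identity and Deligne's bound show that the left side of \eqref{Eq:constantterm} is
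$$\ll C^\epsilon\sum_b\prod_{\ell\in S}w_\ell(b)\sum_{m\neq0}\frac{\tau(|m|)^2}{|m|}|W_\infty(a(bmy))|^2.$$
Here $\tau$ is the divisor function and $b$ runs over the positive $S$-units. Only $b\gg1/C$ contribute. Since $|W_\infty(a(t))|^2\ll|t|^{-\epsilon}$, we get \eqref{Eq:constantterm}.

For $y\ge1/2$, \eqref{Eq:mult} gives $\rho(x+iy)\ll y$. Hence $\|\rho\|^2\ll C^{2\epsilon}\int_{1/2}^\infty y^{1-\epsilon}y^{-2}dy\ll C^{2\epsilon}$. Finally $e_\fc|\varphi|^2\ll\rho$, as the level at $\fd$ is fixed.
\end{proof}

\section{The triple product $L$-function}\label{Sec3}
\subsection{Test vectors}
We keep the setting of Section \ref{Sec:setting}, and may assume that the root number is $+1$. By \cite{Pr,Lo} there is a unique quaternion algebra for which the Jacquet--Langlands transfers of the $\pi_i$ admit a nonzero invariant trilinear form at every place. It is unramified outside $\fd\infty$, and totally definite in case (a). Let $G$ be the corresponding group, and denote the transfers again by $\pi_i$.

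We choose factorizable unit vectors $\varphi_i\in\pi_i$. At the places dividing $\fd\infty$ only finitely many triples of local representations occur. For each of them we fix vectors on which the trilinear form is nonzero, taking weight vectors at the real places. At the primes dividing $\fn_1\fn_2\fn_3$ we use the following table, and elsewhere we use spherical vectors.
$$\begin{array}{c|ccc}
&\text{at }\fn_1&\text{at }\fn_2&\text{at }\fn_3\\\hline
\varphi_1&\text{newform}&K_{\fn_2}\text{-fixed}&K_{\fn_3}\text{-fixed}\\
\varphi_2&K_{\fn_1}\text{-fixed}&\text{newform}&K'_{\fn_3}\text{-fixed}\\
\varphi_3&K'_{\fn_1}\text{-fixed}&K'_{\fn_2}\text{-fixed}&\text{newform}
\end{array}$$

Let $I=\int_{[G]}\varphi_1\varphi_2\varphi_3$. Ichino's formula \cite{Ic} gives
$$|I|^2=P^{o(1)}\frac{L(1/2,\pi_1\times\pi_2\times\pi_3)}{\prod_iL(1,\pi_i,\Ad)}\prod_{v|\fd\fn_1\fn_2\fn_3\infty}\int_{G(F_v)}\prod_i\la g\varphi_{i,v},\varphi_{i,v}\ra\,dg.$$
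The integrals at $\fd\infty$ are fixed positive numbers. Lemma \ref{Lem:localperiod} applies to all the others, so
\begin{equation}\label{Eq:LtoI}
L(1/2,\pi_1\times\pi_2\times\pi_3)\ll P^{1+\epsilon}|I|^2.
\end{equation}

\subsection{Cancellation in a partial trace}
Take the factorizations of Theorem \ref{Theo:flex}, and let $\fr=\fr_2\fr_3$. For $k\in K_\fr$ and $i=2,3$, define
$$H_{i,k}=e'_{\fa_i}(\varphi_i\,\ov{k\varphi_i}).$$

\begin{prop}\label{Prop:variance}
For $\{i,j\}=\{2,3\}$ we have
$$\E_{k\in K_\fr}\|H_{i,k}\|^2\ll P^\epsilon\left(A_i^{-1}+R_j^{-1+2\vartheta}\right).$$
\end{prop}
\begin{proof}
Write $\varphi=\varphi_i$, and let $\kappa$ run over $K'_{\fa_i}$. This group commutes with $K_\fr$, so \eqref{Eq:box} gives
$$\E_k\|H_{i,k}\|^2=\E_\kappa\|e_\fr(\varphi\,\ov{\kappa\varphi})\|^2=\E_\kappa\|e_{\fr_j}\Psi_\kappa\|^2,\qquad\Psi_\kappa=e_{\fr_i}(\varphi\,\ov{\kappa\varphi}).$$
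According to the table, $\varphi$ is $K'_{\fr_j}$-invariant, and hence so is $\Psi_\kappa$. By Lemma \ref{Lem:gap},
$$\|e_{\fr_j}\Psi_\kappa\|^2\ll\|(\varphi\,\ov{\kappa\varphi})^\flat\|^2+R_j^{-1+2\vartheta+\epsilon}\|\Psi_\kappa\|^2.$$
The first term has average $O(1/A_i)$ over $\kappa$, by \eqref{Eq:flat} and Lemma \ref{Lem:Schur}.

For the second term, let $k$ now run over $K_{\fr_i}$ only. Using $|zz'|\le(|z|^2+|z'|^2)/2$, we get
$$\E_\kappa\|\Psi_\kappa\|^2=\E_{k,\kappa}\int(\varphi\cdot k\kappa\varphi)\,\ov{(k\varphi\cdot\kappa\varphi)}\le\E_{k,\kappa}\int|\varphi|^2\cdot k\kappa|\varphi|^2=\big\|e'_{\fa_i}e_{\fr_i}|\varphi|^2\big\|^2.$$
The last norm equals $\|e_{\fn_i}|\varphi^*|^2\|$ for $\varphi^*=t_{\fa_i}^{-1}t_{\fn_j}^{-1}\varphi$. This vector satisfies the hypotheses of Lemma \ref{Lem:mass} with $\fc=\fn_i$, so the norm is $\ll P^\epsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{Theo:flex}}
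As $\varphi_1$ is a $K_\fr$-invariant unit vector,
\begin{equation}\label{Eq:CS}
|I|^2\le\|e_\fr(\varphi_2\varphi_3)\|^2=\E_{k\in K_\fr}\int_{[G]}(\varphi_2\,\ov{k\varphi_2})(\varphi_3\,\ov{k\varphi_3}).
\end{equation}
The first bracket is $K'_{\fa_3}$-invariant and the second is $K'_{\fa_2}$-invariant. So the integral equals $\int H_{2,k}H_{3,k}$. For the same reason,
$$\int H_{2,k}^\flat H_{3,k}^\flat=\int(\varphi_2\,\ov{k\varphi_2})^\flat(\varphi_3\,\ov{k\varphi_3})^\flat.$$
By \eqref{Eq:flat}, the average of this over $k$ is a sum of at most four terms
$$\la\chi\varphi_2\otimes\chi\varphi_3,\ e_\fr(\varphi_2\otimes\varphi_3)\ra,$$
where $K_\fr$ acts diagonally. Since $\chi^2=1$, multiplication by $\chi\otimes\chi$ is a unitary operator commuting with $e_\fr$. So each term is at most $\|e_\fr(\varphi_2\otimes\varphi_3)\|^2$ in absolute value. At every prime dividing $\fr$, one of $\varphi_2,\varphi_3$ is a newform, and Lemma \ref{Lem:Schur} bounds this by $O(1/(R_2R_3))$.

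Next, $H_{2,k}$ is $K_{\fn_1}$-invariant and $H_{3,k}$ is $K'_{\fn_1}$-invariant. Applying Lemma \ref{Lem:gap} in \eqref{Eq:CS}, we obtain
$$|I|^2\ll\frac1{R_2R_3}+N_1^{-1/2+\vartheta+\epsilon}\Big(\E_k\|H_{2,k}\|^2\Big)^{1/2}\Big(\E_k\|H_{3,k}\|^2\Big)^{1/2}.$$
Proposition \ref{Prop:variance} and \eqref{Eq:LtoI} complete the proof.\qed

\subsection{The consequences}
For Theorem \ref{Theo:main}, take $\fr_2=(1)$ and $\fr_3=\fn_3$, and note that $N_2^{-1/2}+N_3^{-1/2+\vartheta}\ll N_2^{-1/2+\vartheta}$. In Corollary \ref{Cor:pure} the three weights are equal, hence balanced, and the three conjugates of $\fp$ are distinct primes of norm $p$.

For Corollary \ref{Cor:ranges}(1), note that $N_3\le P^{1/2}$. If $N_3\ge P^{1/4}$, the bound $P/N_3+(PN_3)^{1/2}$ from Theorem \ref{Theo:main} suffices. Otherwise $N_1\ge P^{1/2}$, and the choice $\fr_i=\fn_i$ gives $N_1+PN_1^{-1/2}\ll P^{3/4}$.

In part (2) we have $N_2N_3\ge P^{1/3}$, so we can arrange that $R=R_2R_3$ lies in $[P^{1/3},P^{1/3+\eta}]$. Then $R\ge N_2,N_3$, that is, $A_2\le R_3$ and $A_3\le R_2$. Theorem \ref{Theo:flex} gives the bound $P^\epsilon(P/R+(PR)^{1/2})$, as required.\qed

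\section{Test vectors for prime power level}\label{Sec4}
From now on $G=\PGL_2/\Q$, we are in the setting of Theorem \ref{Theo:RS}, and $P=MN$. Implied constants may depend on $p$. Let $\psi$ be the standard additive character, which is unramified at $p$, and let $U_j=1+p^j\Z_p$. We put
$$k=\lfloor c/4\rfloor,$$
and assume that $k\ge4$. Otherwise $N$ is bounded and the theorem follows from the convexity bound. The letter $X$ denotes a power of $p$.

\subsection{The ramified representation}
Let $\pi_f$ be the representation generated by $f$. In the Kirillov model at $p$, $n(x)$ multiplies a function of $y$ by $\psi(xy)$, and $a(u)$ replaces $y$ by $uy$. Let $w_N=\zxz01N0\in G(\Q_p)$. It has order $2$, and $w_Nn(x)w_N=\bar n(Nx)$.

\begin{lem}\label{Lem:AL}
There is $\beta\in\Z_p^\times$ such that, in the Kirillov model of $\pi_{f,p}$, the function $w_N1_{U_k}$ is $1_{\beta U_k}$ times a scalar of modulus $1$.
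\end{lem}
\begin{proof}
As $p$ is odd and $c\ge3$, the Langlands parameter of $\pi=\pi_{f,p}$ is induced from a character $\theta$ of an \'etale quadratic algebra $L$. The conductor exponent $c(\theta)$ is $c/2$ if $L$ is split or inert, and $c-1$ if $L$ is ramified. Let $\chi$ be a character of $\Z_p^\times/U_k$, extended by $\chi(p)=1$. Then $c(\chi\circ\Nm)$ is at most $k$, respectively $2k-1$, so $2c(\chi\circ\Nm)\le c(\theta)$.

Under this condition, twisting $\theta$ by $\chi\circ\Nm$ multiplies its $\epsilon$-factor by $\chi(\Nm\,\gamma)$, for an element $\gamma\in L^\times$ independent of $\chi$ \cite[Lemme 4.16]{De}. Moreover $\pi\otimes\chi^{\pm1}$ has conductor $N$ and trivial $L$-factor. The local functional equation then gives
$$w_N(\chi1_{\Z_p^\times})=\epsilon(1/2,\pi)\,\chi(\beta)\,\chi^{-1}1_{\Z_p^\times}$$
with $\beta$ independent of $\chi$. It remains to sum over $\chi$.
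\end{proof}

Let $\kappa$ be the larger of the weights of $f$ and $g$. Let $\varphi\in\pi_f$ be a unit vector which has weight $\kappa$, is spherical at the primes other than $p$, and is proportional to $1_{U_k}$ at $p$.

\begin{prop}\label{Prop:ramified}
For $u\in\Z_p^\times$ and $X\ge p^k$,
$$\E_{|x|=X}\big\|\varphi\cdot\ov{n(x)a(u)\varphi}\big\|^2\ll N^\epsilon\max(1,N/X^2).$$
\end{prop}
\begin{proof}
We first dominate $|\varphi|^2$, after a translation, by a function invariant under part of a torus. Let $T=p^{2k}\in\Q_p$, $\varphi_0=a(T)\varphi$ and $b=\beta T^2/N$, so that $1\le|b|\le p^3$. The vector $\varphi_0$ is fixed by $a(U_k)$. For $x\in p^{k+3}\Z_p$ we have $n(x)\varphi_0=\psi(x/T)\varphi_0$, and by Lemma \ref{Lem:AL} also $\bar n(x)\varphi_0=\psi(bx/T)\varphi_0$. By the Iwahori factorization,
\begin{equation}\label{Eq:eigen}
(1+Z)\varphi_0=\psi(\Tr(\xi Z)/T)\varphi_0\quad\text{for }Z\in p^{k+3}M_2(\Z_p),\qquad\xi=\zxz0b10.
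\end{equation}
A Kirillov function with this property is supported on $T^{-1}U_{k-3}$ and is $U_{k+3}$-invariant. So these functions form a space of dimension at most $p^6$. This space is stable under $\tau(t)=1+t\xi$ for $t\in p^4\Z_p$.

Let $\sigma=\sum_j|\varphi_j|^2$, where the unit vectors $\varphi_j$ agree with $\varphi$ away from $p$ and run through an orthonormal basis of this space at $p$. Then $|\varphi_0|^2\le\sigma$, the function $\sigma$ is fixed by every $\tau(t)$, and $\|e_p\sigma\|\ll N^\epsilon$ by Lemma \ref{Lem:mass}.

For $h\in G(\Q_p)$ put $\Theta(h)=\int_{[G]}\sigma\cdot h\sigma\ge0$, and let $h_x=n(x)a(u)$. The square of the norm in the proposition is at most $\Theta(h_{Tx})$. So it suffices to prove, for every $\delta\in p^\Z$, that
\begin{equation}\label{Eq:Theta}
\E_{|x|=\delta}\Theta(h_x)\ll N^\epsilon\max(1,\delta^{-2}).
\end{equation}
All $h_x$ with $|x|=\delta$ lie in one double coset $\mathcal D$ of $K_p$, of volume $\ll\max(1,\delta^2)$, and
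\begin{equation}\label{Eq:coset}
\int_{\mathcal D}\Theta\le\Vol(\mathcal D)\|e_p\sigma\|^2\ll N^\epsilon\max(1,\delta^2).
\end{equation}

Consider the map $(t,x,t')\mapsto\tau(t)h_x\tau(t')\in\mathcal D$. In the standard basis $\mathsf e,\mathsf h,\mathsf f$ of $\mathfrak{sl}_2$ we have
$$\xi=b\mathsf e+\mathsf f,\qquad\Ad(h_x)\xi=ub\,\mathsf e+u^{-1}(\mathsf f+x\mathsf h-x^2\mathsf e).$$
So the Jacobian of the map has size $\asymp|\det(\xi,\mathsf e,\Ad(h_x)\xi)|=\delta$. The map is at most two-to-one. Indeed the image determines $\Tr(\xi\,\Ad(h_x)\xi)=b(u+u^{-1})-x^2/u$, hence $\pm x$. Given $x$ it determines $t$ and $t'$, because only scalar matrices commute with both $\xi$ and $\Ad(h_x)\xi$.

Since $\Theta(\tau(t)h_x\tau(t'))=\Theta(h_x)$, a change of variables gives $\delta^2\,\E_{|x|=\delta}\Theta(h_x)\ll\int_{\mathcal D}\Theta$. Together with \eqref{Eq:coset} this proves \eqref{Eq:Theta}.
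\end{proof}

\subsection{Twists of a spherical vector}
Let $V$ be any smooth representation of $G(\Q_p)$, and let $v_0\in V$ be $K_p$-fixed. For $j\ge0$ and $m\in\Z_p$, define
\begin{equation}\label{Eq:twist}
v_m^j=p^{-j/2}\sum_{s\in p^{-j}\Z_p/\Z_p}\psi(-ms)\,n(s)v_0.
\end{equation}
This depends only on $m$ modulo $p^j$. For $|s|\le p^j$, $u\in\Z_p^\times$ and $|t|\le p^{-2j}$, we have
\begin{equation}\label{Eq:rules}
n(s)v_m^j=\psi(ms)v_m^j,\qquad a(u)v_m^j=v_{m/u}^j,\qquad\bar n(t)v_m^j=v_m^j.
\end{equation}
The last equality follows from the identity
\begin{equation}\label{Eq:conj}
n(-z)\bar n(t)n(z)=\zxz{1-zt}{-z^2t}{t}{1+zt}.
\end{equation}

\begin{prop}\label{Prop:unramified}
Let $\|\cdot\|$ be the seminorm of a $G(\Q_p)$-invariant positive semidefinite Hermitian form on $V\otimes\ov V$. Suppose that $\|v_0\otimes\ov{n(x)v_0}\|\le1$ whenever $|x|\le X_0$. Then for $m,m'\in\Z_p^\times$:
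\begin{enumerate}
\item $\E_{|x|=X}\|v_m^j\otimes\ov{n(x)v_{m'}^j}\|^2\ll1$ if $p^j<X\le X_0$;
\item $\|v_m^j\otimes\ov{v_{m'}^j}\|\ll j+1$ if $p^j\le X_0$.
\end{enumerate}
The implied constants depend only on $p$.
\end{prop}
\begin{proof}
The case $j=0$ is the hypothesis, so let $j\ge1$. We use repeatedly that eigenvectors of a subgroup with distinct unitary characters are orthogonal.

\emph{Part (1) for $X\ge p^{2j}$.} For all residues $m,m'$ modulo $p^j$, let $S(m,m')$ be the average in question. We have
$$v_0\otimes\ov{n(x)v_0}=p^{-j}\sum_{m,m'}v_m^j\otimes\ov{n(x)v_{m'}^j}.$$
On a summand, $n(s)$ with $|s|\le p^j$ acts by $\psi((m-m')s)$, and $a(1+t)$ with $|t|\le p^j/X$ acts by $\psi(-m'xt)$. So the summands are orthogonal, and $\sum S(m,m')\le p^{2j}$.

Let $u\in\Z_p^\times$. Applying $a(u)$ shows that $S(m/u,m'/u)=S(m,m')$. With $t=(u-1)/x$ we have $|t|\le p^{-2j}$ and, in $\PGL_2$,
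$$a(u)\bar n(t)\,n(x)=n(x)\,a(1/u)\bar n(t/u).$$
Applying $a(u)\bar n(t)$ thus shows that $S(m/u,m'u)=S(m,m')$. So on pairs of units $S$ depends only on the square class of $mm'$. Each of its values there is taken $\gg p^{2j}$ times, and is therefore $O(1)$.

\emph{Part (1) for $p^j<X<p^{2j}$.} We use a $p$-adic form of the C\'ordoba--Fefferman argument for the parabola. Choose $i$ with $p^{2i}\le X\le p^{2i+1}$. Then $1\le i<j\le2i$. Let $s,s'$ run over representatives of $p^{-j}\Z_p/p^{-i}\Z_p$. We have
$$v_m^j\otimes\ov{n(x)v_{m'}^j}=p^{i-j}\sum_{s,s'}\psi(m's'-ms)\,w_{s,s'},\qquad w_{s,s'}=n(s)v_m^i\otimes\ov{n(x+s')v_{m'}^i}.$$
Let $|z|\le X$. By \eqref{Eq:rules} and \eqref{Eq:conj}, the element $a(1+t)$ acts on $n(z)v_m^i$ by $\psi(mzt)$ if $|t|\le p^{-i-1}$, and $\bar n(t)$ acts on it by $\psi(-mz^2t)$ if $|t|\le p^{-3i-2}$. Hence $w_{s,s'}$ is orthogonal to $w_{s_1,s_1'}$ unless $\Delta=s-s_1$ and $\Delta'=s'-s_1'$ satisfy
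$$|m\Delta-m'\Delta'|\le p^{i+1},\qquad|m\Delta(s+s_1)-m'\Delta'(2x+s'+s_1')|\le p^{3i+2}.$$
These imply $|\Delta'(2x+s'+s_1'-s-s_1)|\le p^{3i+2}$. The second factor has absolute value $X$, so $|\Delta'|\le p^{i+2}$, and then $|\Delta|\le p^{i+2}$. Each $w_{s,s'}$ is thus orthogonal to all but at most $p^4$ of these vectors, and
$$\|v_m^j\otimes\ov{n(x)v_{m'}^j}\|^2\ll\E_{s,s'}\|v_m^i\otimes\ov{n(x+s'-s)v_{m'}^i}\|^2.$$
Now average over $|x|=X$ and apply the previous case.

\emph{Part (2).} Expand in the same way with $i=j-1$ and $x=0$. There are $p^2$ terms, with coefficients of size $1/p$. Those with $s=s'$ contribute at most $\|v_m^{j-1}\otimes\ov{v_{m'}^{j-1}}\|$ in total. The others have $|s'-s|=p^j$. On the set $|x|=p^j$, the norm of $v_m^{j-1}\otimes\ov{n(x)v_{m'}^{j-1}}$ is constant on each of the $p-1$ cosets of $p^{1-j}\Z_p$, so it is $O(1)$ by part (1). Induction on $j$ finishes the proof.
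\end{proof}

\section{The Rankin--Selberg $L$-function}\label{Sec5}
We shall prove that, for every integer $1\le r\le k$,
\begin{equation}\label{Eq:RSgoal}
|L(1/2,f\times g)|^2\ll P^\epsilon\left(Mp^{2r}+M^{1/2+\vartheta}Np^{-r}\right).
\end{equation}

\subsection{Preparations on the Eisenstein series}
Let $\mathbf B$ be the upper Borel subgroup, and let $H$ be the height on $G(\A)$, which equals $|y|$ on $n(x)a(y)$ times the standard maximal compact subgroup. For a left $\mathbf B(\Q)$-invariant function $v$, write $E(v)(h)=\sum_{\gamma\in\mathbf B(\Q)\backslash G(\Q)}v(\gamma h)$. Riemann's splitting of the theta integral shows that the completed spherical Eisenstein series satisfies
\begin{equation}\label{Eq:Riemann}
E^*(\cdot,1/2)=E(v_0)-2,\qquad v_0=\Phi\circ H,\qquad\Phi(y)=2\sum_{m\ge1}\int_1^\infty e^{-\pi tm^2/y}\frac{dt}{\sqrt t}.
\end{equation}
The function $\Phi$ is positive and increasing, and $\Phi(y)\ll y^{1/2}\log(2+y)e^{-3/y}$. So all sums below converge absolutely, and no regularization is needed.

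Let $V$ be the span of the $G(\Q_p)$-translates of $v_0$. For $v,v'\in V$ we have
\begin{equation}\label{Eq:split}
E(v)\ov{E(v')}=E(v\ov{v'})+\Off(v,v'),\qquad\Off(v,v')(h)=\sum_{\gamma\ne\gamma'}v(\gamma h)\ov{v'(\gamma'h)}.
\end{equation}

\begin{lem}\label{Lem:off}
If $h\in K_p\,a(D)K_p$, where $D\ge1$ is a power of $p$, then $\|\Off(v_0,hv_0)\|^2\ll\log^6(2D)$.
\end{lem}
\begin{proof}
Let $\Lambda$ be a random unimodular lattice in $\mathbb C$, and let $\Lambda'$ be $D^{-1/2}$ times a random sublattice with cyclic quotient of order $D$. We have to bound the mean square of $\sum\Phi(|u|^{-2})\Phi(|u'|^{-2})$, where $u\in\Lambda$ and $u'\in\Lambda'$ are primitive, taken up to sign, and not parallel. A unimodular lattice has $O(1+t^2)$ primitive vectors of length at most $t$. By the Cauchy--Schwarz inequality the square of the sum is therefore
$$\ll\sum_{u\nparallel u'}\Phi_1(|u|)\Phi_1(|u'|),\qquad\Phi_1(t)=t^{-2}\log^2(2+1/t)e^{-t^2}.$$

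We unfold the sum over $u$, so that $u=y^{-1/2}$ and $\Lambda=y^{-1/2}(\Z+\Z(x+iy))$, with measure $dx\,dy/y^2$. The primitive real vector of $\Lambda'$ has length $y'^{-1/2}$ for some $y'\ge y/D$. The non-real vectors of $\Lambda'$ lie on the horizontal lines of heights $m\sqrt{y'}$, $m\neq0$, with density $\sqrt{y'}$ on each. Horizontal shears preserve the measure on the pairs $(\Lambda,\Lambda')$ with given $y$, and translate each of these rows. So the sum over $u'$ is on average at most
$$\sum_{m\ge1}\sqrt{y'}\int_\R\Phi_1\big(\sqrt{t^2+m^2y'}\big)dt\ll\log^3(2+1/y')e^{-y'}\le\log^3(2+D/y)e^{-y/D}.$$
Integrating this against $\Phi_1(y^{-1/2})\,dy/y^2$ gives $O(\log^6(2D))$.
\end{proof}

From now on $v=v_{-1}^k\in V$, in the notation of \eqref{Eq:twist}. Apply Proposition \ref{Prop:unramified} with $X_0=N$ to the $L^2$-norm of $\Off$, scaled according to Lemma \ref{Lem:off}. For $u\in\Z_p^\times$ we get
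\begin{equation}\label{Eq:offbounds}
\E_{|x|=X}\|\Off(v,n(x)a(u)v)\|^2\ll N^\epsilon\quad(p^k<X\le N),\qquad\|\Off(v,a(u)v)\|\ll N^\epsilon.
\end{equation}

We also need an explicit formula for $v$. Let $w=\zxz0110$, and suppose that $h\in G(\A)$ has $p$-component $n(z)a(t)wn(x)$. Then $H(h)=y\max(1,|x|)^{-2}$, where $y$ is $|t|$ times the height away from $p$. Summing over $s$ in \eqref{Eq:twist} gives
\begin{equation}\label{Eq:vexplicit}
v(h)=p^{-k/2}\psi(-x)1_{|x|\le p^k}\left(\Phi(y)-\Phi(y/p^2)\right).
\end{equation}
The same formula holds with any other function in place of $\Phi$.

\subsection{The period integral}
Define compact subgroups $Y_0\subset Y$ of $G(\Q_p)$ by
$$Y=\{n(x)a(u):|x|\le Np^{-2r},\ u\in U_r\},\qquad Y_0=\{n(x)a(u):|x|\le p^k,\ u\in U_k\}.$$
The index is $[Y:Y_0]=Np^{-3r}$.

Let $\varphi'\in\pi_g$ be a unit vector of weight $-\kappa$ which is the newform at all primes other than $p$. At $p$ we take it proportional to $w_N1_{\beta U_r}$ in the Kirillov model for $\ov\psi$. The function $1_{\beta U_r}$ is a multiple of a twist \eqref{Eq:twist} of the spherical vector, with $j=r$. So \eqref{Eq:rules} shows that $\varphi'$ is $Y$-invariant. Put
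$$I=\int_{[G]}\varphi\,\varphi'\cdot t_ME(v).$$

\begin{lem}\label{Lem:RSlower}
We have $|L(1/2,f\times g)|^2\ll P^{1+\epsilon}p^{-r}|I|^2$.
\end{lem}
\begin{proof}
The sum \eqref{Eq:twist} annihilates the constant in \eqref{Eq:Riemann}. So $I$ is the central value of a Rankin--Selberg integral. It equals $L(1/2,f\times g)$, times a factor of size $P^{o(1)}$, times the local integrals at $\infty$, at the primes dividing $M$, and at $p$.

Let $\kappa_f,\kappa_g$ be the weights. For the section $H^{1/2+s}$, the integral at $\infty$ is a nonvanishing multiple of
$$\Gamma\Big(s+\frac{\kappa_f+\kappa_g-1}2\Big)\prod_{0\le j<|\kappa_f-\kappa_g|/2}\Big(s+\frac12+j\Big),$$
as one sees by moving the raising operators onto the section. It is nonzero at $s=0$. By Lemma \ref{Lem:localperiod}, the primes dividing $M$ contribute $M^{-1/2+o(1)}$.

At $p$ we use the coordinates $a(t)wn(x)$ on $\mathbf N\backslash G$, with measure $|t|^{-1}d^\times t\,dx$. By \eqref{Eq:vexplicit}, the local section at $s=0$ is $(1-p^{-1})p^{-k/2}|t|^{1/2}\psi(-x)1_{|x|\le p^k}$. As $w=a(N)w_N$, Lemma \ref{Lem:AL} shows that for $|x|\le p^k$ the normalized Whittaker functions of $\varphi$ and $\varphi'$ are, up to constants of modulus $1$,
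\begin{equation}\label{Eq:Whit}
\Vol(U_k)^{-1/2}\psi(x)1_{\beta U_k}(Nt),\qquad\Vol(U_r)^{-1/2}1_{\beta U_r}(Nt).
\end{equation}
On their support $|t|=N$. So the local integral has size $\asymp p^{k/2}N^{-1/2}p^{(r-k)/2}=(p^r/N)^{1/2}$.
\end{proof}

\begin{lem}\label{Lem:RSupper}
We have $|I|^2\ll P^\epsilon\left(p^{3r}/N+M^{-1/2+\vartheta}\right)$.
\end{lem}
\begin{proof}
For $h\in Y$ let $G_h=\varphi\,\ov{h\varphi}$. As $\varphi'$ is $Y$-invariant, the argument of \eqref{Eq:CS} and the decomposition \eqref{Eq:split} give $|I|^2\le I^{d}+I^{od}$, where
$$I^d=\E_{h\in Y}\int_{[G]}G_h\cdot t_ME(v\,\ov{hv}),\qquad I^{od}=\E_{h\in Y}\int_{[G]}G_h\cdot t_M\Off(v,hv).$$

\emph{The diagonal term.} Let $W$ be the global Whittaker function of $\varphi$, and let $\Psi=W\cdot t_Mv$. Unfolding gives $I^d=\E_h\la\Psi,h\Psi\ra$, with the inner product taken on $\mathbf N(\A)\backslash G(\A)$. By \eqref{Eq:vexplicit} and \eqref{Eq:Whit}, the support of $\Psi$ at $p$ lies in $\mathbf N(\Q_p)a(\beta/N)wY_0$. By uniqueness in the Bruhat decomposition, only $h\in Y_0$ contribute. Hence $I^d\le p^{3r}N^{-1}\|\Psi\|^2$.

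By \eqref{Eq:vexplicit} and the monotonicity of $\Phi$, we have $|v|^2\le\E_{|s|\le p^k}n(s)v_0^2$. Also $|\varphi|^2$ is invariant under these $n(s)$. Applying \eqref{Eq:constantterm} to $t_M^{-1}\varphi$, we get
$$\|\Psi\|^2=\int_{[G]}|\varphi|^2\,t_ME(|v|^2)\le\int_{[G]}|t_M^{-1}\varphi|^2E(v_0^2)\ll P^{O(\epsilon)}\int_0^\infty y^{-\epsilon}\Phi(y)^2\frac{dy}{y^2}\ll P^{O(\epsilon)}.$$

\emph{The off-diagonal term.} The function $G_h$ is $K_M$-invariant, and $t_M\Off(v,hv)$ is $K'_M$-invariant. By Lemma \ref{Lem:gap},
$$I^{od}\ll\E_h\|G_h^\flat\|\,\|\Off(v,hv)\|+M^{-1/2+\vartheta+\epsilon}\,\E_h\|G_h\|\,\|\Off(v,hv)\|.$$
A quadratic character is trivial on $U_k$. So each vector $\chi\varphi$ in \eqref{Eq:flat} is again proportional to $1_{U_k}$ at $p$, and is orthogonal to $h\varphi$ unless $h\in Y_0$. As $\|G_h^\flat\|\le2$, the first average is $\ll N^\epsilon p^{3r}/N$ by \eqref{Eq:offbounds}.

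In the second average write $h=n(x)a(u)$, and split the range of $x$ into the ball $|x|\le p^k$ and the shells $|x|=X>p^k$. On the ball both norms are independent of $x$, so we may replace it by the shell $X=p^k$. The Cauchy--Schwarz inequality on each shell, Proposition \ref{Prop:ramified} and \eqref{Eq:offbounds} give
$$\E_h\|G_h\|\,\|\Off(v,hv)\|\ll N^\epsilon\sum_{p^k\le X\le Np^{-2r}}\frac X{Np^{-2r}}\max\Big(1,\frac{N^{1/2}}X\Big)\ll N^{2\epsilon}.$$
In the last step we used that $Np^{-2r}\ge N^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{Theo:RS}}
Lemmas \ref{Lem:RSlower} and \ref{Lem:RSupper} together give \eqref{Eq:RSgoal}. We choose $r$ as follows.
\begin{enumerate}
\item If $N\le M^{1/2-\vartheta}$, take $r=1$. The right side of \eqref{Eq:RSgoal} is $\ll P^\epsilon M$.
\item If $M^{1/2-\vartheta}\le N\le M^{2-4\vartheta}$, take $p^{3r}\asymp NM^{-1/2+\vartheta}$. It is $\ll P^\epsilon M^{2\vartheta/3}(MN)^{2/3}$.
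\item If $N\ge M^{2-4\vartheta}$, take $r=k$. It is $\ll P^\epsilon M^{1/2+\vartheta}N^{3/4}$.
\end{enumerate}
Taking square roots proves the theorem.\qed

\end{document}
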